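\documentclass[12pt]{article}
\usepackage[a4paper, margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\m}{\mathfrak{m}}

\begin{document}
\title{The Erd\H{o}s distinct distances problem in three dimensions over prime fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a set $A\subset\F_p^3$ with $|A|\le p$ and with boundedly many points on each isotropic line satisfies
$$|\Delta(A)|\gtrsim |A|^{\frac23},$$
where only a power of $\log|A|$ is lost. The exponent is sharp. The previous exponent was $\frac12$, due to Rudnev, and it cannot be improved without a restriction on isotropic lines. The result holds over every field of characteristic other than two.

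The proof counts congruent triangles, using the rich-point theorem of Pham, Shen, Tran and Xue. The main new ingredient is a bound on the number of isometries that map many points of the set back into it. We obtain this bound from the vanishing of an interpolation determinant.
\end{abstract}

\section{Introduction}

Erd\H{o}s \cite{erdos} asked how few distances $N$ points of $\mathbb{R}^d$ can determine. For $d\ge3$ the grid determines about $N^{2/d}$. Guth and Katz \cite{GK} proved the lower bound $cN/\log N$ in the plane. Tidor, Yu and Zakharov \cite{TYZ} recently proved the bound $N^{2/3-o(1)}$ in $\mathbb{R}^3$, and the preprint \cite{OAI} obtains $c_dN^{2/d}$ in $\mathbb{R}^d$ for all $d\ge3$.

We study the same question over the field $\F_p$ of odd prime order. For $x\in\F_p^d$ and $A\subset\F_p^d$, write
$$\|x\|=x_1^2+\dots+x_d^2,\qquad \Delta(A)=\{\|x-y\|:x,y\in A\}.$$

In the plane, suppose that $p\equiv3\pmod 4$, so that distinct points have nonzero distance. Bourgain, Katz and Tao \cite{BKT} were the first to improve the elementary bound $|A|^{1/2}$. For small sets, the exponent was raised to $\frac8{15}$ by Stevens and de Zeeuw \cite{SdZ}, to $\frac12+\frac{149}{4214}$ by Iosevich, Koh, Pham, Shen and Vinh \cite{IKPSV}, and to $\frac23$ by Murphy, Petridis, Pham, Rudnev and Stevens \cite{MPPRS}. Lewko \cite{Lewko} and Miao and Xie \cite{MX} then proved the Szemer\'edi--Trotter theorem over $\F_p$. Building on this, Pham, Shen, Tran and Xue \cite{PSTX} reached the optimal exponent: $|\Delta(A)|\ge c|A|/\log(2|A|)$ for $|A|\le p$.

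In dimension three there are always \emph{isotropic} lines, that is, lines whose direction $w\ne0$ has $\|w\|=0$. A plane is isotropic if its normal vector is. For large sets, isotropic lines make the threshold $p^2$ of Iosevich and Rudnev \cite{IR} sharp \cite{HIKR}. For small sets, Rudnev \cite{Rudnev} proved that $|\Delta(A)|\ge c\min\{|A|^{1/2},p\}$ unless $A$ lies in an isotropic plane.

In that generality the exponent $\frac12$ is best possible. In suitable coordinates the form is a multiple of $x_1x_2+x_3^2$, and then
$$\{(i-j^2,0,j):1\le i,j\le m\}\cup\{(0,-1,0)\}$$
determines at most $2m$ distances. This set has $m$ points on an isotropic line. We show that without such concentration, the exponent predicted by the grid is the right one.

We write $X\ll Y$ if $X\le CY$, and $X\sim Y$ if $X\ll Y\ll X$. We write $X\lesssim Y$ if $X\ll(\log 2|A|)^CY$. The constants $C$ are absolute.

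\begin{theorem}\label{main}
Let $A\subset\F_p^3$ be a nonempty set with at most $\kappa$ points on each isotropic line. Then
$$|\Delta(A)|\gtrsim\min\left\{\frac{|A|}{\kappa},\,p\right\}^{\frac23}.$$
The same holds for finite $A\subset\F^3$, where $\F$ is any field of odd characteristic $p$, or of characteristic zero with $p=\infty$.
\end{theorem}

\begin{remark}
If $|A|\le p$ and distinct points of $A$ have nonzero distance, as in the planar results above, then $|\Delta(A)|\gtrsim|A|^{2/3}$. The grid $\{1,\dots,n\}^3$ with $27<n^3\le p$ has this property and determines at most $3n^2$ distances, so the exponent is sharp. For $\F=\mathbb{R}$ we obtain a short proof of the theorem of \cite{TYZ}, with a logarithmic loss. We do not obtain the exponent $\frac23$ for $p<|A|\le p^{3/2}$, and we do not claim that the dependence on $\kappa$ is optimal.
\end{remark}

\begin{remark}
Tidor, Yu and Zakharov identified isometries matching $r\ge N^{2/3}$ points as a central obstacle. They bounded their number by $N^3r^{-3/2}\log^{3/2}N$, which is not enough by itself. Under the hypothesis of few distances we prove the bound $N^4r^{-3}$, up to logarithms, on a large subset. This is strong enough to let us count triangles and work with lines in three dimensions.

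Several ideas are borrowed. The use of Beck's theorem to remove collinear points is from \cite{TYZ}, and the use of the Klein quadric follows \cite{RS}. The auxiliary variables in our determinant are modelled on Lewko's slope variable \cite{Lewko}. Section \ref{interp} follows the pattern of Philippon's zero estimates \cite{Phil}. Lemmas \ref{structure} and \ref{hilbert} are versions of results of Walsh \cite{Walsh} and of Chardin and Philippon \cite{CP}; we prove the forms that we need.
\end{remark}

Section \ref{proofmain} deduces Theorem \ref{main} from the bound on isometries. That bound is proved in Section \ref{isom}, using an interpolation statement proved in Section \ref{interp}.

\section{Proof of Theorem \ref{main}}\label{proofmain}

We work over the algebraic closure $k$ of $\F_p$. The first three lemmas are known.

\begin{lemma}[{\cite[Theorem 1]{Lewko}}]\label{ST}
Any $m$ points and $L$ lines in $k^2$ have at most $3(mL)^{2/3}+m+L+2mL/p$ incidences.
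\end{lemma}

By generic projection, the same bound holds in $\PP^3$.

\begin{lemma}[\cite{PSTX}]\label{rich}
Consider $L<p^2/6$ lines in $\PP^3$, at most $s$ in any plane. For $j\ge3$, the number of points on at least $j$ of the lines is $\ll (L^{3/2}+Ls)/j^2+L/j$.
\end{lemma}

\begin{lemma}[{\cite[Corollary 40 and Proposition 43]{Kollar}}]\label{kollar}
(a) Consider $L<p^2/6$ lines in $\PP^3$, at most $s$ in any plane and at most $2s$ in any quadric. Then $\ll L^{3/2}+Ls$ points lie on two or more of them.

(b) If surfaces of degrees $a$ and $b$ have no common component, every reduced subcurve of their intersection has arithmetic genus at most $1+ab(a+b-4)/2$.
\end{lemma}

We next make some reductions. Points lie on a common isotropic line exactly when their mutual distances vanish. A finite set over any field can be specialized to a finite field, keeping its points distinct and preserving which distances are equal. In characteristic zero the finite field can have arbitrarily large characteristic. So we may assume that $A\subset k^3$.

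Keep each point of $A$ with probability $1/\kappa$, and then discard points if necessary. By Chernoff's inequality, we obtain a set $P$ of $N\sim\min\{|A|/\kappa,p\}$ points such that
$$N\le p/3,\qquad\text{and every isotropic line contains $\lesssim1$ points of $P$.}$$
Put $n=N^{1/3}$ and $D=|\Delta(P)|$. We must show that $D\gtrsim n^2$. \emph{From now on we assume that $D\le n^2$.} We also assume that $N$ exceeds a large power of $\log 2|A|$, since otherwise there is nothing to prove. In particular $p$ is large.

\begin{lemma}\label{pairs}
Consider $L\le N^2$ lines in $\PP^3$, at most $s\ge1$ of them in any smooth quadric. Let $E=\sum m^2$, where the sum is over all points and planes incident to $m>s$ of the lines. The number of pairs of lines that meet or coincide is $\lesssim L^{3/2}+Ls+E$.
\end{lemma}

\begin{proof}
We may assume that $s\ge\sqrt L$. Points on more than $s$ lines contribute at most $E$.

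Put a line in class $i$, where $i\ge0$ is the least integer such that every plane through it contains at most $2^is$ of the lines. There are $q\lesssim1$ classes. If class $i$ has $L_i$ lines, then $2^isL_i\ll Ls+E$. By Lemma \ref{rich}, we have $\sum j^2\lesssim Ls+E$, summed over the points on exactly $j$ lines of class $i$ with $3\le j\le s$. A point on $m$ lines, with $2q<m\le s$, is on at least $\max\{3,m/q\}$ lines of one class. Hence such points contribute $\lesssim Ls+E$.

It remains to show that $\ll Ls+E$ points lie on two or more lines. As long as a plane or an irreducible quadric cone contains more than $2s$ of the remaining lines, remove these lines. There are at most $\sqrt L$ steps. In each step the removed lines meet the remaining ones in at most $2L$ points. They meet each other in one point for a cone, and in at most $E$ points in total for the planes. Lemma \ref{kollar}(a) applies to what is left.
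\end{proof}

We apply this lemma through the Klein correspondence. The null directions of a nondegenerate quadratic form on $k^6$ correspond to the lines of $\PP^3$. Two lines meet exactly when the directions are orthogonal. The lines through a point, or in a plane, correspond to a maximal totally isotropic subspace. Each ruling of a smooth quadric corresponds to a smooth conic of null directions.

\begin{lemma}\label{basic}
Every irreducible curve $\gamma$ contains $\lesssim n^2\deg\gamma$ points of $P$. Every plane, and every sphere $\|x-o\|=t$ with $t\in k$, contains $\lesssim n^2$ points of $P$.
\end{lemma}

\begin{proof}
If all distances in $P\cap\gamma$ vanish, this set has $\lesssim1$ points. Otherwise $y\mapsto\|y-x\|$ is nonconstant on $\gamma$ for some $x\in P\cap\gamma$, and B\'ezout's theorem gives $|P\cap\gamma|\le2D\deg\gamma$. In an isotropic plane, the points at a given distance from a fixed point lie on at most two isotropic lines. So such a plane contains $\lesssim D$ points.

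Let $S$ be any other plane or sphere, and suppose that it contains $T$ points of $P$, not counting the centre. To each pair $(x,x')$ of these points we attach a null vector.
\begin{itemize}
\item For a sphere, take $(x-o,x'-o)$, with the form $\|\alpha\|-\|\alpha'\|$.
\item For a plane, use orthonormal coordinates in it and take $(1,x,x',\|x\|-\|x'\|)$, with the form $\|\alpha\|-\|\alpha'\|-\tau\tau'$ in the variables $(\tau,\alpha,\alpha',\tau')$.
\end{itemize}
Each direction comes from $\lesssim1$ pairs. The vectors of $(x,x')$ and $(y,y')$ are orthogonal exactly when $\|x-y\|=\|x'-y'\|$.

A totally isotropic subspace contains $\lesssim T$ of these vectors, because for given $x$ the possible points $x'$ have mutual distance zero. A smooth conic also contains $\lesssim T$ of them. Indeed, the pairs with given $x$ lie in a linear subspace containing $\lesssim T$ of the vectors, and the conic either lies in this subspace or meets it in at most two points. The Cauchy--Schwarz inequality and Lemma \ref{pairs} now give $T^4/D\lesssim T^3$.
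\end{proof}

An \emph{isometry} is a map $x\mapsto Rx+t$ with $R\in O_3(k)$ and $t\in k^3$. The next theorem is the key step, and it is proved in Section \ref{isom}.

\begin{theorem}\label{motions}
There are a set $P'\subset P$ with $|P'|\gtrsim N$, a curve $\Gamma\supset P'$ of degree $\ll n^2$, and a number $r_0\lesssim n^2$ with the following property. If $r(h)=|P'\cap h^{-1}P'|$, then
$$\sum_{h:\ r(h)>r_0}r(h)^3\lesssim N^4,$$
where $h$ runs over isometries.
\end{theorem}

\begin{lemma}\label{cones}
There are sets $P_x\subset P'\setminus\{x\}$, for $x\in P'$, with $\sum_x|P_x|\gtrsim N^2$ and with the following properties. Each line through $x$ contains at most one point of $P_x$. Each irreducible quadric cone with vertex $x$ contains $\lesssim n^2$ points of $P_x$.
\end{lemma}

\begin{proof}
Since $N\le p$, Lemma \ref{ST} shows that $\ll|P'|^2/j^3+|P'|/j$ lines contain $j$ or more points of $P'$. No line contains more than $\lesssim n^2$ points. Hence at least half of the pairs $(x,y)$ span a line with $O(1)$ points.

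For each $y\in P'$ choose a component $\gamma(y)$ of $\Gamma$ through $y$. Call $(x,y)$ bad if $\gamma(y)$ is not a line, lies in an irreducible quadric cone with vertex $x$, and either has degree greater than four or shares this cone with another component that is not a line.

A curve of degree greater than four lies in at most one irreducible quadric. If a curve of degree four lies in two, it is the base curve of their pencil. The vertex of an irreducible cone in this pencil then either corresponds to a simple root of the discriminant or is a singular point of the base curve. So there are $O(1)$ such vertices. It follows that each $y$ is in $\ll\deg\Gamma\ll n^2$ bad pairs.

Discard the bad pairs and the pairs spanning lines with many points. For each $x$, keep one remaining point $y$ on each line through $x$. This defines $P_x$.

Let $C$ be an irreducible quadric cone with vertex $x$. At most $2\deg\Gamma$ points $y\in C$ have $\gamma(y)\not\subset C$. The lines in $C$ pass through $x$, so they account for at most $\deg\Gamma$ further points of $P_x$. The remaining points of $P_x\cap C$ lie on one curve of degree at most four, and Lemma \ref{basic} applies.
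\end{proof}

\paragraph{Proof of Theorem \ref{main}:}
For $x,x'\in P'$, let $L(x,x')$ count the pairs $(y,y')\in P_x\times P_{x'}$ with $\|y-x\|=\|y'-x'\|$. Put $Y=\sum_{x,x'}L(x,x')^2$. Two applications of the Cauchy--Schwarz inequality give $\sum L(x,x')\gtrsim N^4/D$, and then
\begin{equation}\label{Ylow}
Y\gtrsim N^6/D^2.
\end{equation}

Let $\nu(t_1,t_2,t_3)$ count the triples $(x,y,z)$ with $y,z\in P_x$ and
$$\|y-x\|=t_1,\qquad\|z-x\|=t_2,\qquad\|y-z\|=t_3.$$
The number $\mathcal{T}$ of pairs of such triples with the same three distances satisfies
\begin{equation}\label{Tlow}
\mathcal{T}=\sum_{t_1,t_2,t_3}\nu(t_1,t_2,t_3)^2\ge\frac1D\sum_{t_1,t_2}\Big(\sum_{t_3}\nu(t_1,t_2,t_3)\Big)^2=\frac YD.
\end{equation}

Now fix $x$ and $x'$. The pairs counted by $L(x,x')$ give distinct null directions
$$(\alpha,\alpha')=(y-x,\,y'-x')$$
for the form $\|\alpha\|-\|\alpha'\|$. The directions of $(y,y')$ and $(z,z')$ are orthogonal exactly when $\|y-z\|=\|y'-z'\|$. Thus $\mathcal{T}$ counts pairs of meeting lines in $\PP^3$, summed over $x$ and $x'$. We check the hypotheses of Lemma \ref{pairs}.

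On a smooth conic of null directions, one of the projections to $[\alpha]$ and $[\alpha']$ is nonconstant. It is at most two-to-one, and its image is a line or a conic. By Lemmas \ref{basic} and \ref{cones}, the conic contains $\lesssim n^2$ of our directions.

Next consider a maximal totally isotropic subspace. If it contains a nonzero vector $(0,w)$, then $w$ is isotropic, $y'$ lies in an isotropic plane, and each $y'$ leaves $\lesssim1$ choices of $y$. So the subspace contains $\lesssim n^2$ of our directions. Otherwise it is the graph of some $R\in O_3(k)$. It then contains at most $r(h)$ of our directions, where $h(y)=x'+R(y-x)$. A given $h$ arises in this way from $r(h)$ pairs $(x,x')$.

We may therefore apply Lemma \ref{pairs} with some $s$ satisfying $r_0\le s\lesssim n^2$. Summing over $x$ and $x'$, and using Theorem \ref{motions} and H\"older's inequality, we get
\begin{align*}
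\mathcal{T}&\lesssim\sum_{x,x'}\left(L(x,x')^{3/2}+n^2L(x,x')\right)+\sum_{r(h)>r_0}r(h)^3\\
&\lesssim Y^{3/4}N^{1/2}+n^2NY^{1/2}+N^4.
\end{align*}
By \eqref{Tlow}, at least one of
$$Y^{1/4}\lesssim DN^{1/2},\qquad Y^{1/2}\lesssim Dn^2N,\qquad Y\lesssim DN^4$$
holds. Together with \eqref{Ylow}, each of them gives $D\gtrsim n^2$. $\hfill\square$

\section{Isometries that match many points}\label{isom}

This section proves Theorem \ref{motions}. We first attach three degrees to a large part of $P$. For the grid all three are about $n$.

\begin{lemma}\label{structure}
There are a set $P_1\subset P$ with $|P_1|\gtrsim N$ and numbers $1\le\delta_1\le\delta_2\le\delta_3$ with $\delta_1\delta_2\delta_3\sim N$ such that:
\begin{itemize}
\item[(a)] there are coprime polynomials $f_1,f_2$ with $\deg f_i\le\delta_i$ that vanish on $P_1$;
\item[(b)] every curve $\gamma$ contains at most $\delta_3\deg\gamma$ points of $P_1$.
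\end{itemize}
\end{lemma}

\begin{proof}
Repeatedly remove from $P$ the points on an irreducible curve that has the most remaining points per unit degree. These ratios do not increase, and they lie in $[1,N]$. So for some $\beta$, the steps with ratio in $[\beta,2\beta)$ remove a set $P_0$ with $|P_0|\gtrsim N$. Every curve has at most $2\beta$ points of $P_0$ per unit degree, and $P_0$ lies on a curve $\Gamma_0$ of degree at most $N/\beta$. Put $\beta'=\max\{\beta,n\}$.

Counting parameters gives a nonzero polynomial of degree $\ll(N/\beta')^{1/2}\le n$ that vanishes on $\Gamma_0$ if $\beta\ge n$, and on $P_0$ if $\beta<n$. Let $g_i$ be its distinct irreducible factors, of degrees $d_i$. If $\beta\ge n$, assign each component of $\Gamma_0$, with its points, to a factor that vanishes on it. Say that $g_i$ receives $N_i$ points and curves of total degree $c_i$. If $\beta<n$, assign only the points, and put $c_i=\infty$.

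For $M\ge d_i$, the polynomials of degree at most $M$ span a space of dimension $\gg d_iM^2$ modulo $g_i$. Hence some $g_i'$, not divisible by $g_i$, vanishes at the $N_i$ points and has degree $\ll d_i+m_i$, where
$$m_i=\max\left\{1,\ \min\{c_i/d_i,\,(N_i/d_i)^{1/2}\}\right\}.$$
Choose a dyadic range $m\le m_i<2m$ whose factors receive $\gtrsim N$ points, and let $P_1$ consist of these points. Using only these factors, put
$$f_1=\prod_ig_i,\qquad f_2=\sum_ig_i'\prod_{j\ne i}g_j.$$
These polynomials are coprime and vanish on $P_1$. Take $\delta_1=\deg f_1$ and $\delta_2=C(\delta_1+m)$.

We have $\delta_1m^2\ll N$. We also have $\delta_1m\ll N/\beta'$: this follows from $\sum c_i\le N/\beta$ if $\beta\ge n$, and from $\delta_1\ll n$ otherwise. Therefore $\delta_1\delta_2^2\ll N$ and $\delta_1\delta_2\beta\ll N$. It suffices to take $\delta_3=C'N/(\delta_1\delta_2)$.
\end{proof}

Let $\Sigma$ be the surface $f_1=0$ and let $\Gamma$ be the reduced curve $f_1=f_2=0$. Note that $\delta_1\ll n\ll\delta_3$ and $\deg\Gamma\le\delta_1\delta_2\ll n^2$.

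Let $a=(a_1,a_2,a_3)$ be indeterminates. To a pair $(x,x')\in k^3\times k^3$ we attach
$$u=x'-x,\qquad v=x'+x,\qquad b=u+a\times v.$$
For a fixed general $a$, the level sets of $b$ are the graphs of the isometries with a given linear part in $SO_3(k)$. The next statement is proved in Section \ref{interp}.

\begin{proposition}\label{rank}
There is an absolute constant $C_0$ with the following property. Let $K\ge1$ and $g\in O_3(k)$. Let $e$ be an integer with
$$C_0\le e\le\min\{n,\ K\delta_1^2\delta_2/n^2\},$$
and put $d=\lceil n^2/e\rceil$. For $Z\subset P_1\times gP_1$, form the matrix whose rows are indexed by $Z$ and whose columns are the values of the monomials in $b$ and $v$ with exponents at most $d$ in each $b_i$ and at most $e$ in each $v_i$. This matrix has rank $\gg|Z|/K^2$ over $k(a)$.
\end{proposition}

\begin{lemma}\label{det}
Let $1\le K\lesssim1$. There is $r_1\lesssim n^2$ such that, for $r_1\le r\le K\delta_1^2\delta_2$, the number of isometries $h$ with $|P_1\cap h^{-1}P_1|\ge r$ is $\lesssim N^4/r^3$.
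\end{lemma}

\begin{proof}
We may assume that $r\le N$. Take $M$ such isometries, all with the same determinant. Compose them with a suitable $g\in O_3(k)$, so that they reverse orientation and none has linear part $-I$. The graph $G_h$ of each resulting isometry $h$ contains at least $r$ points of $P_1\times gP_1$.

Let $\lambda\ge1$ be chosen below, and put $e=\lfloor r/(\lambda n^2)\rfloor$ and $d=\lceil n^2/e\rceil$. If $r\ge C_0\lambda n^2$, Proposition \ref{rank} applies. Using it repeatedly, we partition $P_1\times gP_1$ into $q\ll K^2\log N$ sets $Z_i$, each with linearly independent rows. For each $i$ choose a nonzero maximal minor $\Phi_i\in k[a]$. Then $\deg\Phi_i\le3d|Z_i|$.

Fix $h$, with linear part $R$. Since $-R$ is a nontrivial element of $SO_3(k)$, the image of $I+R$ is a plane $\omega^\perp$. So $v$ ranges over a translate of $\omega^\perp$ on $G_h$. The direction space $H$ of $G_h$ is totally isotropic for the form $u\cdot v$.

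For $v,v'\in\omega^\perp$ write $v\times v'=[v,v']\,\omega$. If $(u,v)\in H$ and $v'\in\omega^\perp$, then $u\cdot v'$ depends only on $v$ and $v'$, and it is alternating. Hence it equals $c[v,v']$ for a constant $c$, and
$$(u+a\times v)\cdot v'=\tau(a)[v,v'],\qquad\text{where }\ \tau(a)=c+a\cdot\omega.$$
So after a constant linear change of the coordinates $b_i$, two of them have the following form on $G_h$: a function of $a$ alone, plus $\tau$ times an affine function of $v$. Call the third coordinate $b_0$.

Modulo $\tau^e$, each of our monomials is then a $k[a]$-linear combination, on $G_h$, of the products of $1,b_0,\dots,b_0^{3d}$ with the monomials of degree at most $4e$ in two coordinates of $v$. The number of these products is
$$\rho\ll de^2\ll r/\lambda.$$
Row operations over the local ring $k[a]_{(\tau)}$ therefore make all but $\rho$ of the rows indexed by $Z_i\cap G_h$ divisible by $\tau^e$.

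The plane $\tau=0$ determines $H$. So isometries giving the same plane have disjoint graphs, and they involve disjoint sets of rows. Consequently
$$\sum_he\left(|Z_i\cap G_h|-\rho\right)\le\deg\Phi_i\le3d|Z_i|.$$
Choose $\lambda\lesssim1$ so that $q\rho\le r/2$, and put $r_1=C_0\lambda n^2$. Summing over $i$ gives $Mer\le6dN^2$. Hence $M\ll\lambda^2N^4/r^3$.
\end{proof}

An isometry that matches many more than $\delta_1^2\delta_2$ points will have to match components of $\Sigma$ or of $\Gamma$. The next two lemmas count such isometries. Call a point $x$ of a variety $X$ \emph{rigid} if at most $48$ isometries fix $x$ and preserve $X$.

\begin{lemma}\label{rigid}
(a) Let $X$ be a component of $\Sigma$ that is not a plane or a sphere. The points of $X$ that are not rigid lie on a curve of degree $\ll(\deg X)^2$.

(b) Let $X$ be a component of $\Gamma$ that is not a line, with geometric genus $g$. All but $O(\deg X+g)$ smooth points of $X$ are rigid.
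\end{lemma}

\begin{proof}
Note that $2\deg X<p$. Let $x$ be a smooth point of $X$, placed at the origin, and let $\m$ be the maximal ideal of its local ring. Call $x$ \emph{ordinary} in the following cases:
\begin{itemize}
\item in (a), if no nonzero combination of the functions $1,y_1,y_2,y_3,\|y\|$ lies in $\m^4$;
\item in (b), if the linear forms span $\m/\m^3$.
\end{itemize}

We first bound the set of points that are not ordinary. In (b), choose two linear forms that are linearly independent on $X$ together with $1$. Their Wronskian is nonzero because $p>\deg X$, and it has $3\deg X+6(g-1)$ zeros \cite{SV}. Every other smooth point is ordinary.

In (a), denote the five functions by $\phi_i$; they are linearly independent on $X$. Let $F$ be the equation of $X$, where we may assume $\partial_3F\ne0$. Consider the derivations $(\partial_3F)\partial_j-(\partial_jF)\partial_3$ of $k(X)$, for $j=1,2$. Let $V_l\subset k(X)^5$ consist of the vectors $c$ with $\sum c_i\,\theta\phi_i=0$ for every product $\theta$ of at most $l$ of these derivations. Then $\dim V_1=2$.

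Suppose that $V_l=V_{l+1}\ne0$. Then $V_l$ is stable under the derivations, so a vector in its reduced echelon basis consists of $p$-th powers $c_i^p$. The polynomial $\sum c_i(x)^p\phi_i$ then vanishes on $X$ to order at least $p$ at a general point $x$. This contradicts B\'ezout's theorem. Hence $V_3=0$, and some $5\times5$ minor of the matrix $(\theta\phi_i)$ is nonzero on $X$. It has degree $\ll\deg X$, and the points where neither it nor $\partial_3F$ vanishes are ordinary.

Now let $x$ be ordinary, and let $R\in SO_3(k)$ preserve $X$. Then $R$ is semisimple or unipotent. Suppose first that it is semisimple, with eigenvalues $\lambda,1,\lambda^{-1}$.

In (b), its eigenvalues $\chi,\chi^2$ on $\m/\m^3$ are two of these three. So $\lambda$ has order at most $3$.

In (a), its eigenvalues on $\m/\m^4$ include $\lambda,\lambda^{-1},1,1$. They are the monomials of degree $1$, $2$ and $3$ in the eigenvalues on $\m/\m^2$. The latter are $\{\lambda,\lambda^{-1}\}$ or $\{1,\lambda^{\pm1}\}$. In either case $\lambda$ has order at most $4$.

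Suppose next that $R\ne I$ is unipotent. It has order $p$ and lies in a one-parameter unipotent group whose orbits are closed and of degree at most two. Since $p>2\deg X$, the whole group preserves $X$.

In (b), $X$ is then a single orbit or is fixed pointwise. This is impossible, because $X$ contains the fixed point $x$ and is not a line.

In (a), $F$ is invariant under the group. So it is a polynomial in $\|y\|$ and $w\cdot y$, where $w$ is the fixed isotropic vector. By smoothness, we may scale $F$ so that its part of degree one in these two quantities is $w\cdot y+c\|y\|$. On $X$ we get $w\cdot y\in\m^2$, and then $w\cdot y+c\|y\|\in\m^4$. This is a contradiction.

Thus the stabilizer in $SO_3(k)\cong PGL_2(k)$ has only elements of order at most $4$. By the classification of finite subgroups of order prime to $p$, it has at most $24$ elements. Hence $x$ is rigid.
\end{proof}

\begin{lemma}\label{lines}
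Let $\mathcal{M}$ be a set of $\ll N/\delta_3$ non-isotropic lines, with $\lesssim n^2/\delta_3$ of them in any plane. Suppose that each direction that occurs is shared by between $m$ and $2m$ of the lines. Let $r_{\mathcal M}(h)$ count the points of $P_1\cap h^{-1}P_1$ that lie on a line $\ell\in\mathcal{M}$ with $h\ell\in\mathcal{M}$. Then
$$\sum_{h:\ r_{\mathcal M}(h)>2\delta_3}r_{\mathcal M}(h)^3\lesssim N^4.$$
\end{lemma}

\begin{proof}
Let $\nu$ be the number of directions. Then $\nu m\ll N/\delta_3\ll n^2$, and each line contains at most $\delta_3$ points of $P_1$. It suffices to count tuples $(h,x_1,x_2,x_3)$ in which $x_i\in P_1\cap h^{-1}P_1$ lies on a line $\ell_i$, with $\ell_i,h\ell_i\in\mathcal{M}$, and the three lines are not all equal.

{\bf Case 1:} The lines are not all parallel, say $\ell_1$ is not parallel to $\ell_2$.

Represent the directions by unit vectors $\omega$. The null directions $(\omega,\pm\omega')$ give $2\nu^2$ lines in $\PP^3$. A rotation that matches $j$ directions is a point on $j$ of these lines. By Lemma \ref{ST}, for $j\ge C(1+\nu^2/p)$ there are $\ll\nu^4/j^3+\nu^2/j$ points on at least $j$ lines. For smaller $j$ we count pairs of lines. Thus the linear part $R$ of $h$ and the three directions can be chosen in $\lesssim\nu^4(1+\nu^2/p)$ ways.

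There are then $\ll m^4$ choices of $\ell_1,\ell_2,\ell_3$ and $h\ell_1$. These determine $h$ up to a translation along $h\ell_1$. So $h\ell_2$ lies in a given plane, and it determines $h$. It has $\lesssim\min\{m,n^2/\delta_3\}$ possible positions. Since $\nu^2m\ll n^4\le np$, the number of tuples is
$$\lesssim(\nu m)^4\delta_3^3\left(\frac{n^2}{\delta_3}+\frac{\nu^2m}{p}\right)\ll\frac{N^4n}{\delta_3}\ll N^4.$$

{\bf Case 2:} The lines are parallel.

Fix their direction and the direction of their images, in $\nu^2$ ways. On each of the two perpendicular planes, choose coordinates in which the form is $\xi\eta$. Up to exchanging the coordinates, $h$ induces a map
$$(\xi,\eta)\mapsto(\lambda\xi+c,\ \lambda^{-1}(\eta+c')).$$
It sends $(\xi,\eta)$ to $(\xi',\eta')$ exactly when $(\lambda,c,c')$ lies on the line $c=\xi'-\lambda\xi$, $c'=\lambda\eta'-\eta$. This gives at most $4m^2$ distinct lines in $k^3$.

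A plane whose equation involves both $c$ and $c'$ contains at most $2m$ of them, since $(\xi,\eta)$ then determines $(\xi',\eta')$. For any other plane, either $\xi,\xi'$ or $\eta,\eta'$ are prescribed, so it contains $\lesssim(n^2/\delta_3)^2$ of them. Let $j\le2m$ be the number of lines through a point. By Lemma \ref{rich}, and by counting pairs when $j=2$,
$$\sum_{j\ge2}j^3\lesssim m^4+m^3n^4/\delta_3^2,$$
where the sum is over points. The induced map and the point $hx_1$ determine $h$ up to two choices. So the number of tuples is
$$\lesssim\nu^2\delta_3^4\left(m^4+m^3n^4/\delta_3^2\right)\ll N^4+N^3n^4/\delta_3\ll N^4.\qedhere$$
\end{proof}

\paragraph{Proof of Theorem \ref{motions}:}
Let $\Lambda$ be a sufficiently large power of $\log2|A|$. Say that $\Sigma$ is \emph{thin} if $\delta_1\le\delta_2/\Lambda$, and that $\Gamma$ is \emph{thin} if $\delta_2\le\delta_3/\Lambda$. For $x\in P_1$, choose components $\sigma(x)$ of $\Sigma$ and $\gamma(x)$ of $\Gamma$ through $x$.

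If $\Sigma$ is thin, discard the points $x$ for which $\sigma(x)$ is a plane or a sphere. By Lemma \ref{basic}, there are $\lesssim\delta_1n^2\ll N/\Lambda^{2/3}$ of them. Also discard the remaining points $x$ that are not rigid on $\sigma(x)$. By Lemma \ref{rigid}, there are $\ll\delta_1^2\delta_3\ll N/\Lambda$ of these.

If $\Gamma$ is thin, discard its singular points, and the points that are not rigid on components other than lines. By Lemma \ref{kollar}(b), the number of singular points and the sum of the genera of the components are both $\ll\delta_1\delta_2^2$. So by Lemma \ref{rigid} we lose $\ll N/\Lambda$ points. Next discard the points on those lines of $\Gamma$ that contain fewer than $\delta_3/\Lambda$ of the remaining points. This again loses $\ll N/\Lambda$ points.

The surviving lines are not isotropic, and their sets of remaining points are disjoint. By Lemma \ref{basic}, a plane contains $\lesssim n^2/\delta_3$ of them, and $\delta_3\lesssim n^2$ if there are any. Group them dyadically by the number of lines sharing their direction. Keep a group $\mathcal{M}$ containing the most points, and discard the points on the other lines.

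Let $P'$ be the set that is left. Then $|P'|\gtrsim N$. Call $x\in P'\cap h^{-1}P'$ \emph{special} for $h$ if $\Sigma$ is thin and $h\sigma(x)=\sigma(hx)$, or if $\Gamma$ is thin and $h\gamma(x)=\gamma(hx)$. We claim that
\begin{equation}\label{nonspecial}
\#\{x\in P'\cap h^{-1}P':\ x\text{ is not special for }h\}\ll\Lambda^2\delta_1^2\delta_2.
\end{equation}

If neither $\Sigma$ nor $\Gamma$ is thin, this holds because $N\ll\Lambda^2\delta_1^2\delta_2$.

If only $\Gamma$ is thin, then $h\gamma(x)\not\subset\Gamma$ for each point $x$ counted in \eqref{nonspecial}, because $hx$ is a smooth point of $\Gamma$. So $f_1$ or $f_2$ does not vanish on $h\gamma(x)$. B\'ezout's theorem gives at most $\delta_2\deg\Gamma\le\Lambda\delta_1^2\delta_2$ points.

If $\Sigma$ is thin, these points lie on the curves $\sigma\cap h^{-1}\sigma'$, where $\sigma$ and $\sigma'$ are components of $\Sigma$ with $h\sigma\ne\sigma'$. These curves have total degree at most $\delta_1^2$. If $\Gamma$ is not thin, they contain at most $\delta_1^2\delta_3\le\Lambda\delta_1^2\delta_2$ points.

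Finally suppose that both are thin, and let $\gamma$ be a component of these curves through a point $x$ that is not special. If $f_2$ vanished on both $\gamma$ and $h\gamma$, we would have $\gamma=\gamma(x)$ and $h\gamma=\gamma(hx)$, and $x$ would be special. So $\gamma$ contains at most $\delta_2\deg\gamma$ points of $P'\cap h^{-1}P'$. This proves \eqref{nonspecial}.

Let $K=C\Lambda^2$ with $C$ large, and let $r_1$ be given by Lemma \ref{det}. Put $r_0=r_1$ if there are no lines in $\mathcal M$, and $r_0=\max\{r_1,8\delta_3\}$ otherwise. By Lemma \ref{det} and dyadic summation, the isometries with $r_0<r(h)\le K\delta_1^2\delta_2$ contribute $\lesssim N^4$.

For every other $h$ with $r(h)>r_0$, at least half of the matched points are special. If at least $r(h)/4$ of them lie on lines of $\mathcal{M}$ that $h$ maps into $\mathcal{M}$, we apply Lemma \ref{lines}. Otherwise at least $r(h)/4$ of them are rigid points of a matched component. By rigidity, each pair $(x,hx)$ occurs in this way for $O(1)$ isometries. For these isometries we therefore have $\sum r(h)\ll N^2$, and hence $\sum r(h)^3\ll N^4$. $\hfill\square$

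\section{Interpolation along a generic rotation}\label{interp}

It remains to prove Proposition \ref{rank}. We begin with a lower bound for Hilbert functions.

Let $U$ be the span of the monomials in $x_1,\dots,x_m$ whose exponent of $x_i$ is at most $d_i$, where $m\le9$ and $d_i\ge1$. Let $U^s$ be the corresponding space with bounds $sd_i$. For an irreducible variety $W\subset k^m$, let $\deg_UW$ be the degree of its closure in the projective embedding given by $U$. We use two standard facts.
\begin{itemize}
\item The restriction of $U$ to $W$ has dimension at most $\deg_UW+\dim W$.
\item Any $\dim W$ members of $U$ have at most $\deg_UW$ isolated common zeros on $W$, counted with intersection multiplicity.
\end{itemize}

\begin{lemma}\label{hilbert}
Let $J\subset U$ be a subspace of codimension $\rho$, and let $\mathfrak a$ be the ideal that it generates.

(a) The image of $U^s$ in $k[x]/\mathfrak a$ has dimension at most $s^m\rho$.

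(b) For a component $W$ of the zero set of $J$, let $\ell(W)$ be the length of $k[x]/\mathfrak a$ at the generic point of $W$. Then $\sum_W\ell(W)\deg_UW\ll\rho$.
\end{lemma}

\begin{proof}
(a) Fix a monomial order. Let $x^\alpha\in U^s$ and put $\alpha'=\lfloor\alpha/s\rfloor$. If $x^{\alpha'}$ is the leading monomial of $f\in J$, then $x^\alpha$ is the leading monomial of $x^{\alpha-\alpha'}f\in U^s\cap\mathfrak a$. Only $\rho$ exponents $\alpha'$ fail this condition, and each comes from at most $s^m$ exponents $\alpha$.

(b) Adjoin $w$ general members of $U$ to $J$. This does not increase $\rho$. It turns each component $W$ of dimension $w$ into $\deg_UW$ isolated zeros, each of length at least $\ell(W)$. So it suffices to bound the total length of the isolated zeros.

Choose $F_1,\dots,F_m\in J$ for which these zeros $z$ are still isolated, and put $\mathcal{R}=\prod_z\mathcal{O}_z/(F_1,\dots,F_m)$. By (a), it is enough to show that $U^m$ maps onto $\mathcal{R}$. We use the Bezoutian, as in \cite{SS}. Write
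$$F_i(x)-F_i(y)=\sum_jG_{ij}(x,y)(x_j-y_j),\qquad G_{ij}\in U\otimes U,$$
and put $B=\det(G_{ij})\in U^m\otimes U^m$. By Cramer's rule, $(x_j-y_j)B=0$ in $\mathcal{R}\otimes\mathcal{R}$. Hence the elements $(\mathrm{id}\otimes\varphi)B$, where $\varphi$ runs over the linear functionals on $\mathcal{R}$, form an ideal of $\mathcal{R}$. This ideal lies in the image of $U^m$.

If the ideal were proper, then $B(z,y)$ would be zero in $\mathcal{R}$ for some $z$. But $B(z,y)$ is the determinant of a matrix expressing the $F_i(y)$ in terms of the $y_j-z_j$. By Wiebe's lemma \cite[Section 2.3]{BH}, it generates the nonzero socle of $\mathcal{O}_z/(F_1,\dots,F_m)$. This is a contradiction.
\end{proof}

\begin{lemma}\label{count}
An irreducible variety $W\subset k^6$ of dimension $t$ contains $\ll w_t\deg W$ points of $P_1\times gP_1$. Here $w_t$ is the product of the first $t$ of the numbers $\delta_3,\delta_3,\delta_2,\delta_2,\delta_1,\delta_1$.
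\end{lemma}

\begin{proof}
Let $X\subset k^3$ be irreducible of dimension $s\ge1$. We claim that some polynomial of degree $\ll\delta_{4-s}$ vanishes on $P_1\cap X$ but not on $X$. Unless $X$ is a component of $\Gamma$, we can take $f_1$ or $f_2$.

If $X$ is a component of $\Gamma$, take all $d_i$ equal to $M=\lceil C\delta_3\rceil$, and let $J$ consist of the members of $U$ that vanish on $X$. Since $f_1,f_2\in J$, the curve $X$ is a component of the zero set of $J$. By Lemma \ref{hilbert}, the restriction of $U$ to $X$ has dimension $\gg\deg_UX\ge M\deg X$. For large $C$ this exceeds $|P_1\cap X|$, which proves the claim.

The claim also holds for $gP_1$. If $t\ge1$, one of the two projections of $W$ to $k^3$ has dimension at least $\lceil t/2\rceil$. So the points in question lie in a proper section of $W$ by a hypersurface of degree $\ll\delta_{4-\lceil t/2\rceil}$. The lemma follows by B\'ezout's theorem and induction on $t$.
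\end{proof}

We now work in $k^9$ with coordinates $(a,b,v)$. For $j\ge0$, let $U_j$ be the span of the monomials with exponents at most $d$ in each $a_i$ and $b_i$, and at most $e+j$ in each $v_i$. Put $U=U_0$, and recall that $e\le d$. For $W\subset k^6$, written in the coordinates $(u,v)$, define the \emph{cylinder}
$$\widetilde W=\{(a,\,u+a\times v,\,v):a\in k^3,\ (u,v)\in W\}.$$

\begin{lemma}\label{degree}
If $W\subset k^6$ is irreducible of dimension $t$, then $\deg_U\widetilde W\gg d^3c_t\deg W$, where
$$(c_0,\dots,c_6)=(1,\ d,\ d^2,\ d^2e,\ d^3e,\ d^3e^2,\ d^3e^3).$$
\end{lemma}

\begin{proof}
Three members of $U$ restrict $a$ to $d^3$ general values. For the other $t$ equations, we use products of $d$ general affine functions of $b$, or products of $e$ general affine functions of $v$ or of $(b,v)$. It is therefore enough to fix a general $a$ and find $\gg\deg W$ isolated zeros on $W$, with multiplicity, for the following general affine equations:
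\begin{itemize}
\item $t$ equations in $b$, if $t\le2$;
\item two equations in $b$ and one in $(b,v)$, if $t=3$;
\item three equations in $b$ and $t-3$ in $v$, if $t\ge4$.
\end{itemize}
We use Kleiman's theorem \cite{Kleiman}: in a homogeneous variety over any algebraically closed field, a general translate of one subvariety meets another in the expected dimension or not at all.

Let $t\le3$. In $\PP^6$, the affine functions of $b$ have as their base locus the plane $u+a\times v=0$ in the hyperplane at infinity. For general $a$, this is a general member of one family of planes on the four-dimensional quadric $u\cdot v=0$. The part of the closure of $W$ at infinity has dimension $t-1$. So it misses this plane if $t\le2$. If $t=3$ it meets the plane in a finite set, which the general equation in $(b,v)$ avoids. Our equations therefore have $\deg W$ zeros on the closure of $W$, none of them at infinity.

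Let $t\ge4$. Embed $k^6$ in a smooth quadric $Q\subset\PP^7$ by $(1:u:v:u\cdot v)$, and let $\eta$ be the hyperplane class. The closure of $W$ has codimension less than three in $Q$, so its class is $\mu\eta^{6-t}$ for an integer $\mu$. We have $\deg W\le2\mu$. The three equations in $b$ define a general member of one family of $3$-planes in $Q$, and $v$ gives affine coordinates on it. This $3$-plane meets the closure of $W$ in a cycle of dimension $t-3$ and degree $\mu$, with no component at infinity. The remaining equations cut out $\mu$ points.
\end{proof}

\paragraph{Proof of Proposition \ref{rank}:}
We have $de\ge n^2$, $e\le K\delta_1^2\delta_2/n^2$ and $\delta_1\delta_2\delta_3\sim n^3$. These give
$$\delta_3\ll Kd,\qquad\delta_2\delta_3^2\ll Kd^2e,\qquad e\ll K\delta_1,\qquad N^2\le d^3e^3.$$
Hence $w_t\ll K^2c_t$ for every $t$. By Lemmas \ref{count} and \ref{degree}, every irreducible $W\subset k^6$ satisfies
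\begin{equation}\label{density}
d^3\,|Z\cap W|\ll K^2\deg_U\widetilde W.
\end{equation}

Let $\rho(Z)$ be the dimension of the restriction of $U$ to $\widetilde Z$. We will show that
\begin{equation}\label{goal}
d^3|Z|\ll K^2\rho(Z).
\end{equation}
This suffices. Indeed, the restriction of a member of $U$ is a vector of polynomials in $a$ of degree at most $6d$, and it lies in the column space of our matrix. If the matrix has rank $r$, such a vector is determined by $r$ fixed coordinates. So $\rho(Z)\ll rd^3$.

Let $T$ be a large absolute constant, and put $C_0=7T$. For $0\le j\le7T$, let $I_j$ consist of the members of $U_j$ that vanish on $\widetilde Z$. Since $U_j\subset U^2$, Lemma \ref{hilbert}(a) shows that $I_j$ has codimension $\ll\rho(Z)$ in $U_j$. By Lemma \ref{hilbert}(b), the components $V$ of its zero set satisfy
\begin{equation}\label{budget}
\sum_V\ell(V)\deg_UV\ll\rho(Z).
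\end{equation}
The implied constant does not depend on $T$.

Let $X_l$ denote differentiation in $a_l$ with $u$ and $v$ held fixed. In the coordinates $(a,b,v)$,
$$X_l=\partial_{a_l}+(\mathbf{e}_l\times v)\cdot\partial_b,$$
where $\mathbf e_l$ is the $l$-th standard basis vector. Thus $X_lI_j\subset I_{j+1}$.

For each $z\in Z$, choose a chain $V_0\supset V_1\supset\dots\supset V_7\supset\widetilde{\{z\}}$ in which $V_i$ is a component of the zero set of $I_{iT}$. The dimensions lie between $3$ and $9$, so $V_i=V_{i+1}$ for some $i$. Call this variety $V$, and let $\mathfrak p$ be its ideal. We distinguish two cases.

{\bf Case 1:} Every $X_l$ preserves $\mathfrak p$.

Then all iterated derivatives of members of $I_{iT}$ vanish on $V$. In the coordinates $(a,u,v)$, these members have degree at most $6d<p$ in $a$. By Taylor's formula, they vanish on the smallest cylinder containing $V$. Since $V$ is a component of their zero set, it is itself a cylinder. By \eqref{density} and \eqref{budget}, the set $Z_1$ of points $z$ in this case satisfies
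$$d^3|Z_1|\ll K^2\rho(Z).$$

{\bf Case 2:} There are $X=X_l$ and $\varphi\in\mathfrak p$ with $X\varphi\notin\mathfrak p$.

In the local ring of $k^9$ at $V$, let $\mathfrak q_j$ be the ideal of those $G$ for which $G,XG,\dots,X^jG$ all vanish on $V$. For $1\le j\le T<p$ we have $\varphi^j\in\mathfrak q_{j-1}\setminus\mathfrak q_j$. Also $I_{iT}\subset\mathfrak q_T$, because $I_{(i+1)T}$ vanishes on $V$. Hence $\ell(V)>T$.

Let $Z_2$ be the set of points $z$ in this case. The varieties $V$ that occur cover $\widetilde{Z_2}$, so \eqref{budget} gives
$$\rho(Z_2)\le\sum_V(\deg_UV+9)\ll\rho(Z)/T.$$
We fix $T$ so that $\rho(Z_2)\le\rho(Z)/2$.

Now repeat the argument with $Z_2$ in place of $Z$, and continue until no points remain. The bounds from Case 1 form a geometric series, and their sum is \eqref{goal}. $\hfill\square$

\end{document}
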